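# Integrability or Chaos: a Dichotomy for the Heavy Top Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the real dynamics of a heavy rigid body with a fixed point. We prove that the Euler–Poisson equations have Smale horseshoes and positive topological entropy unless the body is a top of Euler, Lagrange or Kovalevskaya. On the zero level of the area integral the only further exception is the top of Goryachev and Chaplygin. The parameters of the body are not assumed small or generic. The main tool is a criterion which converts the monodromy of a normal variational equation into chaotic motions near a real saddle.

## 1. Equations of motion and motivation

In a frame attached to the body, a heavy rigid body with a fixed point obeys the Euler–Poisson equations
$$\dot M=M\times JM+N\times L,\qquad \dot N=N\times JM. \tag{1}$$
Here $M$ is the angular momentum, $N$ is the unit vertical vector, and $J$ is the inverse of the inertia matrix. The constant vector $L$ lies along the line joining the fixed point to the centre of mass. If $L\ne0$ we scale it to $|L|=1$. As for every real body, the principal moments $A,B,C>0$ satisfy
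$$A\le B+C,\qquad B\le C+A,\qquad C\le A+B. \tag{2}$$
The body is *symmetric* if two of them coincide. On each manifold
$$\mathcal M_\chi=\{|N|=1,\ \langle M,N\rangle=\chi\}$$
system (1) is Hamiltonian with two degrees of freedom, and $H=\frac12\langle M,JM\rangle+\langle N,L\rangle$. We write $\mathcal E_{\chi,h}$ for the compact level $\mathcal M_\chi\cap\{H=h\}$.

An additional polynomial first integral exists in four classical cases.

1. Euler: $L=0$.
2. Lagrange: $A=B$, $L_1=L_2=0$.
3. Kovalevskaya: $A=B=2C$, $L_3=0$.
4. Goryachev–Chaplygin: $A=B=4C$, $L_3=0$, on $\mathcal M_0$ only.

Ziglin [21, 22, 23] showed that this list is complete.

**Theorem 1 (Ziglin).** *System (1) has an additional real meromorphic first integral only in cases 1–3. For a symmetric body it has one on $\mathcal M_0$ only in cases 1–4.*

Maciejewski and Przybylska [14] reproved the second statement by differential Galois theory. Both proofs of it find an obstruction in complex time, and neither tells how the body moves. Our aim is to show that every non-classical top has real chaotic motions.

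Call a level $\mathcal E_{\chi,h}$ *chaotic* if it is regular and the flow on it has positive topological entropy. By Katok's theorem ([8], and [13] for flows), this is equivalent to the existence of a hyperbolic periodic orbit with a transversal homoclinic orbit, that is, of a horseshoe. In particular, all levels close to a chaotic one are chaotic.

**Theorem 2.** *The manifold $\mathcal M_0$ contains a chaotic level if and only if the body belongs to none of the cases 1–4. More precisely, outside these cases:*

*(a) if the body is symmetric, there is $h_0>0$ such that $\mathcal E_{0,h}$ is chaotic for all $h\in(1-h_0,1)$, or for all $h\in(1,1+h_0)$;*

*(b) if it is not symmetric, $\mathcal E_{0,h}$ is chaotic for all large $h$.*

**Theorem 3.** *System (1) has a chaotic level if and only if the body is not a top of Euler, Lagrange or Kovalevskaya.*

The "only if" parts are standard. An analytic integral is constant on a component of a level which carries a horseshoe [16]. Since horseshoes persist, such an integral depends on the known ones on an open set, and hence everywhere.

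**Remark 1.** Part (b) is in substance the work of Kozlov, Ziglin and Dovbysh on the perturbed Euler top [10, 21, 6]. We include a short proof for completeness. That method fails for a symmetric body, whose free motion has no separatrices. For symmetric bodies, results on the real dynamics were obtained when $C/A$ is small by Kozlov and Treshchev [11], and when $L_3=0$ and $A>4C$ by Bolotin [3]. Perturbations of the Lagrange top were studied in [7, 19]. The stochastic layer of the Goryachev–Chaplygin top for $\chi\neq0$ was observed numerically [4]. To our knowledge, part (a) for a general symmetric body, and hence the complete classification, is new.

Section 2 gives two criteria for chaos near a saddle. Section 3 studies the variational equations along pendulum motions of the top. Sections 4 and 5 prove Theorems 2 and 3, and Section 6 contains comments. The facts we need about one special linear equation are in the Appendix.

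## 2. Theory

### 2.1 Two criteria

In this section $H$ is a real analytic Hamiltonian with two degrees of freedom and compact levels. It has an equilibrium $O$ with $H(O)=0$ and exponents $\pm1,\pm\kappa$, where $0<\kappa\ne1$. The unstable and stable manifolds of $O$ are $W^u$ and $W^s$.

A *loop* is an orbit homoclinic to $O$. On a section of a loop inside $H=0$, the manifolds $W^u$ and $W^s$ trace two analytic curves. The *order* $m$ of the loop is their intersection multiplicity, so $m=1$ means that the loop is transversal. We call the loop *odd* if $m$ is finite and odd.

For transversal loops, the first criterion is due to Turaev and Shilnikov [18].

**Theorem 4.** *Let $\kappa>1$. Suppose that two different odd loops leave $O$ tangent to the same half-line of the eigenspace of $1$, and return tangent to the same half-line of the eigenspace of $-1$. Then the flow on $H=h$ has positive topological entropy for all small $h$ of one sign.*

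For the second criterion we assume the following symmetry.

**(S)** The function $H$ and the point $O$ are preserved by two commuting analytic involutions, a symplectic one $\mathcal S$ and an antisymplectic one $\mathcal R$. On the fixed surface $\mathcal N$ of $\mathcal S$, the function $H$ is the energy of a pendulum with upper equilibrium $O$ and exponents $\pm1$. The involution $\mathcal R$ interchanges the two separatrices $\sigma_\pm$ of this pendulum.

The normal variational equation (NVE) along $\sigma_\pm$ is the variational equation restricted to the $(-1)$-eigenspace of $d\mathcal S$. If $2\kappa\notin\mathbb Z$, it has real Frobenius solutions $\zeta_\pm=e^{\pm\kappa t}\phi_\pm(e^{-t})$, with $\phi_\pm$ analytic and non-zero at $0$. Write a non-zero real solution which decays as $t\to-\infty$ in the form $\alpha\zeta_++\beta\zeta_-$. The loop is transversal exactly when $\alpha\ne0$. Its *reflection coefficient*
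$$\rho=\alpha\beta\; d^2H_O\big(\phi_+(0),\phi_-(0)\big)$$
is defined up to a positive factor. Let $\rho_\pm$ be the coefficients of $\sigma_\pm$.

**Theorem 5.** *Assume (S), with $1/2<\kappa<1$. Suppose that $\sigma_\pm$ are transversal and $\min(\rho_+,\rho_-)\ne0$. Let $\omega\not\subset\mathcal N$ be an odd loop with $\mathcal R\omega=\omega$. If $\omega$ is transversal, or if $\kappa>2/3$, then the flow on $H=h$ has positive topological entropy for all small $h$ of one sign.*

### 2.2 Gluing of loops

Choose analytic canonical coordinates $U=(u,v)$, $S=(s,w)$ in which $W^u_{\rm loc}=\{S=0\}$ and $W^s_{\rm loc}=\{U=0\}$. Then
$$H=us+\kappa vw+O\big(|U||S|(|U|+|S|)\big),\qquad \dot U=H_S,\quad \dot S=-H_U .$$
After a dilation, the remainder carries a factor $\delta$, as small as we wish, on a fixed large ball. Put $\Lambda=\operatorname{diag}(1,\kappa)$ and $\lambda=\min(1,\kappa)$.

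We use Shilnikov's boundary value problem [17]. For $|S_0|,|U_1|\le2$ and $\tau>0$ there is a solution with $S(0)=S_0$ and $U(\tau)=U_1$, continuous in these data, such that
$$|S(t)|\le3e^{-\lambda t},\qquad |U(t)|\le 3e^{-\lambda(\tau-t)}. \tag{3}$$
Indeed, for small $\delta$ the variation of constants formula is a contraction in the norm with these weights. We call this solution a *passage*.

For each loop we choose an exit section, on which one component of $U$ equals $\pm1$. Let $y$ be the other component of $U$, counted from its value on the loop, and let $\xi$ be the component of $S$ conjugate to $y$. Likewise, on an entry section one component of $S$ equals $\pm1$. The other, counted from the loop, is $x$, and its conjugate is $\eta$. On the level $h$ the flow along the loop gives a map
$$(x,\eta)=\Pi(y,\xi,h),\qquad d\eta\wedge dx=dy\wedge d\xi,\qquad \Pi^\eta(y,0,0)=ay^m+\dots,\quad a\neq0. \tag{4}$$

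Consider a cyclic word of loops. Let $\eta_j$, $\xi_{j+1}$ and the energy $E_j$ be those of the passage with data $x_j,y_{j+1},\tau_j$. Every solution $(x_j,y_j,\tau_j)$ of
$$(x_j,\eta_j)=\Pi_j(y_j,\xi_j,h),\qquad E_j=h, \tag{5}$$
with small $x_j,y_j$ and large $\tau_j$, gives a periodic orbit of energy $h$ which follows the word.

We shall realise in this way, for a fixed $h$, all sequences of two distinguished loops which have even period. The times between successive symbols will be bounded independently of the sequence. The closure of these orbits is then a compact invariant set, and the two exit sections form a cross-section of it. The itinerary maps the return map continuously onto the full shift on two symbols. Hence the entropy is positive.

### 2.3 Proof of Theorem 4

For both loops take sections $u=u_0$ and $s=s_0$, with the same $u_0,s_0\in\{\pm1\}$. By (3) and variation of constants,
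$$e^tS(t)=e^{(1-\Lambda)t}S_0+O(\delta),$$
and similarly for $U$. Evaluating $H$ at $t=\tau/2$, we get
$$E=e^{-\tau}\big(u_0s_0+O(\delta)+o(1)\big),\qquad\tau\to\infty .$$
Fix a small $\delta$. Let $h$ have the sign of $u_0s_0$, and let $e^{-\tau_j}\in[\,|h|/3,\,3|h|\,]$. For small $h$, the function $E_j-h$ has opposite signs at the ends of this interval. Moreover $\xi_j,\eta_j=O(h)$.

Fix a small $r$ and then $r'\ll r$, and let $|x_j|\le r$, $|y_j|\le r'$. For small $h$, the function $x_j-\Pi_j^x$ has opposite signs at $x_j=\pm r$. Since the loops are odd, $\Pi_j^\eta-\eta_j$ has opposite signs at $y_j=\pm r'$. The Poincaré–Miranda theorem now solves (5) for every word. ∎

### 2.4 Proof of Theorem 5

**Step 1: coordinates.** We can choose the coordinates so that $\mathcal S(u,v,s,w)=(u,-v,s,-w)$. As $1<1/\kappa<2$, Poincaré's theorem linearises the flow on $W^u$ analytically. The linearising map tangent to the identity is unique, so it commutes with $\mathcal S$. Its cotangent lift is the identity on $W^s$. Doing the same for $W^s$, we obtain
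$$H=us+\kappa vw+O(|U|^2|S|^2).$$

A pendulum rotates when $h>0$. We may therefore assume that $\sigma_\iota$, $\iota=\pm1$, exits through $u=\iota$ and enters through $s=\iota$.

The loops $\omega$ and $\mathcal S\omega$ exit at the points $U=(b,\pm1)$ and enter at the points $S=(b',\pm1)$, and they have the same map $\Pi$. The $v$-axis and the $w$-axis are the only analytic invariant curves in $W^u$ and $W^s$ with their tangents, so $\mathcal R$ interchanges them. It also maps the half-axis $u>0$ to the half-axis $s<0$. Hence $\operatorname{sgn}b'=-\operatorname{sgn}b$.

**Step 2: the energy of a passage.** Now (3) gives
$$S(t)=e^{-\Lambda t}S_0+O(\tau e^{-\kappa(\tau+t)}),\qquad U(t)=e^{-\Lambda(\tau-t)}U_1+O(\tau e^{-\kappa(2\tau-t)}). \tag{6}$$
Consider a passage from $\sigma_\iota$ to $\omega$ or $\mathcal S\omega$, with $S_0=(\iota,x)$, $U_1=(b+y,\pm1)$ and $x=O(e^{-\kappa\tau})$. Since $2\kappa>1$, we have, uniformly on $[0,\tau]$,
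$$S(t)=e^{-t}\big((\iota,0)+o(1)\big),\qquad v(t)=\pm e^{-\kappa(\tau-t)}(1+o(1)).$$

Write $\dot w=-\kappa w+g$, where $g=O(|U||S|^2)$. The function $g$ is odd in $(v,w)$, so
$$g=k(s)v+O(u^2+v^2+w^2),\qquad k(s)=O(s^2).$$
For fixed $t$, the quantity $e^{\kappa(t+\tau)}g$ tends to $\pm k(\iota e^{-t})e^{2\kappa t}$, uniformly in the data. It is also $O(e^{-2(1-\kappa)t})$. By dominated convergence,
$$w(\tau)=xe^{-\kappa\tau}\pm(I_\iota+o(1))e^{-2\kappa\tau},\qquad I_\iota=\int_0^\infty k(\iota e^{-t})e^{2\kappa t}dt .$$
Evaluating $H$ at $t=\tau$, we find
$$E=(b+y)\xi\pm\kappa xe^{-\kappa\tau}+(\kappa I_\iota+o(1))e^{-2\kappa\tau},\qquad \xi=\iota e^{-\tau}(1+o(1)). \tag{7}$$

On the $s$-axis the NVE is $\dot v=\kappa v$, $\dot w=-\kappa w+k(s)v$. Its Frobenius solutions are $e^{\kappa t}(1,O(e^{-2t}))$ and $e^{-\kappa t}(0,1)$. By transversality, we can normalise the solution decaying at $-\infty$ so that $(v,w)=(1,r_\iota)$ on the entry section. Then
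$$\rho_\iota=\kappa\lim_{t\to\infty}vw=\kappa(r_\iota+I_\iota).$$
So for $x=\pm r_\iota e^{-\kappa\tau}$ the main part of (7) is $(b+y)\xi+\rho_\iota|\xi|^{2\kappa}$.

A passage from $\omega$ or $\mathcal S\omega$ to $\sigma_{\iota'}$ is treated in the same way, with time reversed. Its coefficient $\rho'_{\iota'}$ is defined by the solution decaying at $+\infty$. Applying $\mathcal R$, we see that $\rho'_{\iota'}$ is a positive multiple of $\rho_{-\iota'}$.

**Step 3: one block.** Our words consist of blocks $\sigma_\iota\,\omega\,\sigma_{\iota'}$ and $\sigma_\iota\,(\mathcal S\omega)\,\sigma_{\iota'}$. Step 4 will reduce the equations of a block to the limit form of
$$(x,\eta)=\Pi(y,\xi,h),\qquad (b+y)\xi+\rho_\iota|\xi|^{2\kappa}=h=(b'+x)\eta+\rho'_{\iota'}|\eta|^{2\kappa}. \tag{8}$$
Here $\Pi$ is the map of $\omega$, $\iota=\operatorname{sgn}\xi$ and $\iota'=\operatorname{sgn}\eta$. Put
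$$(x,y)=|h|^p(\hat x,\hat y),\qquad(\xi,\eta)=|h|^q(\hat\xi,\hat\eta),\qquad\hat h=\operatorname{sgn}h.$$
Divide the four equations by $|h|^p$, $|h|^{mp}$, $|h|$ and $|h|$, and let $h\to0$. There are three cases.

*(i) $b\ne0$.* Take $p=0$, $q=1$ and $\hat h=-1$. The limit is
$$(\hat x,0)=\Pi(\hat y,0,0),\qquad (b+\hat y)\hat\xi=(b'+\hat x)\hat\eta=-1 .$$
As $m$ is odd, the solution with $\hat x=\hat y=0$ is isolated and has index $\pm1$. For this solution $\iota'=-\iota$.

*(ii) $b=0$, $m=1$.* Take $p=q=1/(2\kappa)$ and $\iota'=-\iota$. Since $q<1<2q$, the limit is
$$(\hat x,\hat\eta)=D\Pi\,(\hat y,\hat\xi),\qquad \rho_\iota|\hat\xi|^{2\kappa}=\rho'_{-\iota}|\hat\eta|^{2\kappa}=\hat h ,$$
where $D\Pi$ is the derivative in $(y,\xi)$ at the origin. If some $\rho_\iota$ is negative, there is a non-degenerate solution with $\hat h=-1$. Otherwise both coefficients are positive, and for $\hat h=1$ there is a non-degenerate solution for each $\iota$.

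*(iii) $b=0$, $m\ge3$.* Take $p=1/(m+1)$ and $q=m/(m+1)$. Here $\kappa>2/3$, so $2\kappa q>1$. Let $\nu=\partial_y\Pi^x(0)$. By (4), $\nu\ne0$ and $\partial_\xi\Pi^\eta(0)=-1/\nu$. The limit is
$$\hat x=\nu\hat y,\qquad \hat\eta=a\hat y^m-\hat\xi/\nu,\qquad \hat y\hat\xi=\hat x\hat\eta=\hat h ,$$
which reduces to $\nu a\hat y^{m+1}=2\hat h$. For $\hat h=\operatorname{sgn}(\nu a)$ there are two opposite non-degenerate solutions.

In every case we have either a solution with $\iota\iota'=\hat h$, or two solutions with opposite pairs $(\iota,\iota')$. So any even number of blocks can be arranged cyclically with $\iota'_j\,\iota_{j+1}=\hat h$. Also, in every case $\theta:=|h|^{\kappa q}$ satisfies
$$|h|^\kappa\le\theta\le|h|^{1/2}.$$

**Step 4: the full system.** Take such an arrangement, and choose the middle loop of each block, $\omega$ or $\mathcal S\omega$, at will. Each block contributes nine unknowns to (5). We rescale them as follows.

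- The coordinates $x,y$ of the middle loop are divided by $|h|^p$.
- The coordinates $x,y$ of the two loops $\sigma$ are divided by $\theta$.
- The durations $\tau,\tau'$ of the passages before and after the middle loop are replaced by $\hat\xi=\iota e^{-\tau}|h|^{-q}$ and $\hat\eta=\iota'e^{-\tau'}|h|^{-q}$.
- The duration $\tau''$ of the passage to the next block is replaced by $d=e^{-\tau''}/|h|$.

The new unknowns range over a fixed compact set on which $\hat\xi\hat\eta d\ne0$. We divide the energy equations by $|h|$ and the equations of the loops $\sigma$ by $\theta$. Those of the middle loop are divided as in Step 3.

For the passage between two blocks, (6) gives
$$v(0),\ w(\tau'')=O\big(\theta|h|^\kappa+|h|^{2\kappa}\ln|h|^{-1}\big)=o(\theta),\qquad E=\iota'_j\iota_{j+1}e^{-\tau''}+o(h).$$
Hence in the limit $d=1$ and the blocks decouple.

The map $\Pi_\iota$ of $\sigma_\iota$ satisfies $\Pi_\iota(0,0,h)=0$, because $\mathcal N$ is invariant. Its equations therefore tend to the linear system
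$$(x/\theta,\ \pm|\hat\xi|^\kappa)=D\Pi_\iota\,(y/\theta,\,0).$$
By transversality this system has a unique solution, and $x/\theta=\pm r_\iota|\hat\xi|^\kappa$. The loop $\sigma_{\iota'}$ is handled in the same way. After we eliminate these variables, (7) shows that the remaining limit equations are exactly those of Step 3.

Thus the limit system of each block has a single zero, of index $\pm1$, in a small box. There are only finitely many types of blocks. So on the boundary of a product of such boxes, the maximum norm of the limit map has a positive lower bound independent of the word. Each equation involves at most two adjacent blocks, so the convergence as $h\to0$ is also uniform in the word. For all small $h$ of sign $\hat h$, system (5) therefore has degree $\pm1$ for every word, and is solvable. ∎

## 3. Particular solutions and variational equations

Let the body be symmetric, and not a top of Euler or Lagrange. After a scaling and a rotation of the frame,
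$$A=B=1,\qquad \varepsilon:=1/C-1\ne0,\qquad L=(L_1,0,L_3),\quad L_1>0,\ L_3\ge0 .$$
Condition (2) means $\varepsilon\ge-1/2$. Put
$$X=L_1N_3-L_3N_1,\qquad Y=N_2,\qquad V=\langle N,L\rangle,\qquad P=\langle M,L\rangle .$$
On $\mathcal M_0$, equations (1) give
$$\begin{aligned}
&\dot M_1=L_3Y+\varepsilon M_2M_3, &&\dot M_2=X-\varepsilon M_1M_3, \\
&\dot M_3=-L_1Y, &&\dot P=\varepsilon L_1M_2M_3,\\
&\dot X=VM_2-Y(P+\varepsilon L_3M_3), &&\dot Y=N_3M_1-(1+\varepsilon)N_1M_3,\\
&\dot N_3=N_1M_2-YM_1, &&\ddot N_3=(V-|M|^2)N_3-L_3 .
\end{aligned} \tag{9}$$
The relation $\langle M,N\rangle=0$ reads
$$PV+M_2Y+(L_1M_3-L_3M_1)X=0. \tag{10}$$
The upper equilibrium $O=\{M=0,\ N=L\}$ has energy $1$. Its exponents are $\pm1$ in the direction $X$ and $\pm\kappa$ in the direction $Y$, where
$$\kappa^2=1+\varepsilon L_1^2 .$$
We apply Section 2 to $H-1$. The only critical values of $H$ on $\mathcal M_0$ are $\pm1$.

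### 3.1 Motion in the meridian plane

Condition (S) holds with
$$\mathcal S:(M_1,M_3,N_2)\mapsto-(M_1,M_3,N_2),\qquad \mathcal R:(M_2,N_2)\mapsto-(M_2,N_2),$$
the other variables being unchanged. Here $\mathcal N=\{M_1=M_3=N_2=0\}$. On $\sigma_+$,
$$M_2=\frac2{\cosh t},\qquad X=\dot M_2,\qquad N_1=L_1-2\,\frac{L_1-L_3\sinh t}{\cosh^2t}.$$
Let $m_1,m_3,n,p$ be the variations of $M_1,M_3,Y,P$. By (9) and (10), the NVE is
$$\dot m_3=-L_1n,\qquad \dot p=\varepsilon L_1M_2m_3,\qquad N_1p+L_1M_2n+Xm_3=0. \tag{11}$$
These equations give $M_2\dot m_3-\dot M_2m_3=N_1p$. With $p=M_2f$, they become
$$\ddot f=\big(1+\varepsilon L_1N_1(t)\big)f,\qquad m_3=\frac{\dot f-f\tanh t}{\varepsilon L_1}. \tag{12}$$
This is equation (17) of the Appendix, with $\Delta^2=\frac14+2\varepsilon L_1(L_1-iL_3)$.

**Lemma 1.** *If $1<C\le2$, then $2/3<\kappa<1$, the loops $\sigma_\pm$ are transversal, and $\min(\rho_+,\rho_-)<0$.*

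*Proof.* We have $-1/2\le\varepsilon<0$, so $1/2\le\kappa^2<1$. The coefficient in (12) is positive. Hence the solution asymptotic to $e^{\kappa t}$ at $-\infty$ is positive and convex, and $\alpha>0$ in the notation of Lemma 5.

On the normal plane at $O$, the quadratic part of $H$ is $\frac12(\kappa^2m_3^2/L_1^2-n^2)$. For the Frobenius solutions $f\sim e^{\pm\kappa t}$, the leading coefficients of $(m_3,n)$ are
$$c_\pm(1,\mp\kappa/L_1),\qquad c_\pm=\frac{\pm\kappa-1}{\varepsilon L_1}.$$
On this pair $d^2H_O$ takes the value $2\kappa^2c_+c_-/L_1^2$, which is positive. So $\rho_+$ has the sign of $\beta$. The equation along $\sigma_-$ is obtained by reversing time, so $\rho_-$ has the sign of $\beta'$.

For $\Delta^2=\frac14+z$, the inequality $|\operatorname{Re}\Delta|<1/2$ is equivalent to $(\operatorname{Im}z)^2<-\operatorname{Re}z$. Here it reads $2|\varepsilon|L_3^2<1$, which is true. Thus $\operatorname{Re}\cos\pi\Delta>0$, and $\beta+\beta'<0$ by Lemma 5. ∎

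### 3.2 Case $L_3=0$. Motion in the equatorial plane

When $L_3=0$ there is a second pair of involutions,
$$\mathcal S':(M_1,M_2,N_3)\mapsto-(M_1,M_2,N_3),\qquad \mathcal R':(M_3,N_3)\mapsto-(M_3,N_3).$$
In the time $t'=t/\sqrt C$ they satisfy (S), with normal exponent $\sqrt C$. On the equatorial loops, $N_1=1-2/\cosh^2t'$ and $M_3^2=4C/\cosh^2t'$. By the last equation of (9), the variation $f$ of $N_3$ satisfies
$$\frac{d^2f}{dt'^2}=\Big(C-\frac{2C(2C+1)}{\cosh^2t'}\Big)f. \tag{13}$$

**Lemma 2.** *Let $L_3=0$ and $1/4<C<1$. Then the meridian and the equatorial loops are transversal. The reflection coefficients of the equatorial loops are non-zero unless $C=1/2$.*

*Proof.* We use Lemma 6. In (13), $\ell=2C$ and $0<\ell-\sqrt C<1$, so the equatorial loops are transversal. For them
$$\beta=\beta'=\frac{\sin2\pi C}{\sin\pi\sqrt C}.$$
In (12) we have $1<\kappa<2$ and $\ell(\ell+1)=2(\kappa^2-1)<\kappa(\kappa+1)$. Hence $\ell<\kappa$, and the meridian loops are transversal. ∎

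## 4. Proof of Theorem 2

For a symmetric body we first construct a loop outside the meridian plane. We then determine the direction in which it leaves $O$, and apply one of the two criteria. Non-symmetric bodies are treated at the end.

### 4.1 A symmetric loop

Let $Y=0$. Then $N_1M_1+N_3M_3=0$, and (9) shows that $\dot Y=0$ only on $\mathcal N$. So the surface
$$\Sigma=\{H=1,\ Y=0,\ \dot Y<0\}\subset\mathcal M_0$$
is transversal to the flow. It is invariant under $\mathcal R$. The angle $\vartheta$ of $(N_1,N_3)$ and $M_2$ are coordinates on it, and $\mathcal R(\vartheta,M_2)=(\vartheta,-M_2)$.

The functions $X,Y$ are coordinates on $W^u_{\rm loc}$. For a small $r$, consider the orbit in $W^u$ through the point
$$(X,Y)=r(\cos\varphi,\sin\varphi),\qquad 0<\varphi<\pi.$$
In its past $Y>0$. We claim that it reaches $\Sigma$. Otherwise $M_3$ decreases from $0$ for all time, and is a negative constant on the limit set of the orbit. Then $Y\equiv0$ on this set. So the set lies in $\mathcal N$, where $M_3=0$, a contradiction.

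Let $\gamma(\varphi)$ be the first point of the orbit in $\Sigma$, and let $\mu(\varphi)$ be the value of $M_2$ there. The map $\gamma:(0,\pi)\to\Sigma$ is an injective analytic immersion.

**Lemma 3.** *The function $\mu$ is positive near $0$ and negative near $\pi$. If it changes sign at $\varphi_0$, then the orbit $\omega$ through $\gamma(\varphi_0)$ is an odd loop, and $\mathcal R\omega=\omega$.*

*Proof.* Take the solution of the NVE along $\sigma_+$ which decays at $-\infty$ and has $n>0$ initially. Suppose that $n$ has no zero. Then $m_3<0$ for all $t$. But $\sigma_+$ passes through both poles $N=(0,0,\pm1)$, and there the linearised relation $\langle M,N\rangle=0$ reads $\pm m_3+M_2n=0$. This is impossible at one of the poles.

So $n$ has a first zero, and it is simple. As $\varphi\to0$, the function $Y/\varphi$ converges to a positive multiple of $n$, in $C^1$ on bounded time intervals. Hence $\gamma(\varphi)$ tends to the point of $\sigma_+$ at this zero, where $M_2>0$. In the same way, as $\varphi\to\pi$ it tends to a point of $\sigma_-$, where $M_2<0$.

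In particular, $\Gamma=\gamma((0,\pi))$ is a connected analytic curve which is closed as a subset of $\Sigma$. The point $\gamma(\varphi_0)$ is fixed by $\mathcal R$. So $\omega$ is a symmetric loop, and the traces of $W^u$ and $W^s$ along it are $\Gamma$ and $\mathcal R\Gamma$.

Suppose that their contact has infinite order. Then $\Gamma=\mathcal R\Gamma$, and the ends of these curves on $\sigma_+$ coincide. Thus the first zero of $n$ is also the last zero of the corresponding function for the solution decaying at $+\infty$. The two solutions are then proportional. So our solution decays at both ends, and $n$ has exactly one zero. By the first equation of (11), $m_3$ has no zero. By the second, $p$ is strictly monotone. But $p\to0$ at both ends, a contradiction.

It remains to find the parity of the order. If $\Gamma$ is locally a graph $M_2=g(\vartheta)$, then $g$ changes sign and $\mathcal R\Gamma$ is the graph of $-g$. Otherwise $\Gamma$ is a graph $\vartheta=g(M_2)$, and the two curves differ by the odd function $g(M_2)-g(-M_2)$. In both cases the order is odd. ∎

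### 4.2 The strong unstable orbit

Let $C<1$, so that $\varepsilon>0$ and $\kappa>1$. Exactly one of the above orbits leaves $O$ tangent to the $Y$-axis. It lies on the strong unstable curve, and we denote its parameter by $\varphi_*$.

**Lemma 4.** *If $C<1$ and $L_3>0$, then $\mu(\varphi_*)>0$.*

*Proof.* Put $Z=-\dot N_3=YM_1-N_1M_2$. The strong unstable curve is analytic and $\mathcal S$-invariant, so $X$ and $M_2$ are even functions of $Y$ on it. To leading order, (9) gives
$$M_1=\frac{L_3}{\kappa}Y,\qquad M_3=-\frac{L_1}{\kappa}Y,\qquad P=O(Y^3),\qquad X=aY^2,\qquad M_2=bY^2,$$
where
$$2\kappa a=b+\varepsilon L_1L_3/\kappa,\qquad 2\kappa b=a+\varepsilon L_1L_3/\kappa^2.$$
Hence
$$b=\frac{3\varepsilon L_1L_3}{\kappa(4\kappa^2-1)}>0,\qquad a>0,\qquad Z=\frac{L_3(\kappa^2+2)}{\kappa(4\kappa^2-1)}Y^2+\dots$$
So $X$, $M_2$ and $Z$ are positive near $t=-\infty$.

Let $t_1$ be the time of arrival at $\Sigma$. Suppose that one of the three functions vanishes, for the first time, at $t_0\le t_1$. On $(-\infty,t_0]$ we have $M_3<0$, $P<0$ and $N_3<L_3$. On this interval the last equation of (9) shows that
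$$N_3\ge0\quad\Longrightarrow\quad \dot Z\ge L_3-N_3>0. \tag{14}$$

Assume first that $t_0<t_1$, so that $Y(t_0)>0$. At $t_0$ we argue as follows.

- If $X=0$, then (10) gives $V\ge0$, and so $\dot X>0$. This is impossible at a first zero. Hence $X>0$.
- If $M_2=0$, then $YM_1=Z\ge0$, and so $\dot M_2>0$. This is again impossible.
- If $Z=0$, we use the identity $(1-N_3^2)M_2=-M_3YN_3-N_1Z$, which follows from $\langle M,N\rangle=0$. It gives $N_3\ge0$, and (14) yields a contradiction.

So all three functions are positive for $t<t_1$.

Suppose now that $M_2(t_1)=0$. Then $Z(t_1)=0$, and (14) forces $N_3<0$. Therefore $N_1M_1=-N_3M_3<0$. If $M_1<0$ and $N_1>0$, then $\dot Y>0$ by (9), which is false on $\Sigma$. Hence $M_1>0$, and $\dot M_2=X-\varepsilon M_1M_3>0$. This is impossible at a first zero. ∎

### 4.3 Symmetric bodies

We now prove part (a). There are four cases.

*Case $C>1$.* Lemma 3 gives an odd symmetric loop outside $\mathcal N$. Lemma 1 gives the other hypotheses of Theorem 5.

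*Case $C<1$, $L_3>0$.* By Lemmas 3 and 4, $\mu$ changes sign at some $\varphi_0\ne\varphi_*$. The corresponding odd loop $\omega$ leaves $O$ tangent to the eigenspace of $1$. As $\mathcal R\omega=\omega$, it returns tangent to the eigenspace of $-1$. The map $d\mathcal S$ fixes both eigenspaces pointwise. The loop $\mathcal S\omega$ differs from $\omega$, since it leaves with $Y<0$. Theorem 4 applies to $\omega$ and $\mathcal S\omega$.

*Case $L_3=0$, $C<1/4$.* This is the range of Bolotin [3]. Now $\varphi_*=\pi/2$ corresponds to an equatorial loop, and $\mu(\pi/2)=0$. Along this loop, $-\partial N_3/\partial\varphi$ is a solution $f$ of (13) which decays at $-\infty$ and is initially positive. Since $2C<\sqrt C$, Lemma 6 gives $f'(0)>0$.

On $\Sigma$ we have $\dot N_3=N_1M_2$, and $N_1=-1$ at $\gamma(\pi/2)$. Hence $\mu'(\pi/2)>0$. So $\mu$ changes sign in $(0,\pi/2)$, and we conclude as in the previous case.

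*Case $L_3=0$, $1/4<C<1$, $C\ne1/2$.* Apply Theorem 5 to the involutions $\mathcal S',\mathcal R'$, taking the meridian loop $\sigma_+$ as $\omega$. This loop is $\mathcal R'$-symmetric, and $1/2<\sqrt C<1$. Lemma 2 gives the other hypotheses.

Only $L_3=0$ with $C=1/2$ or $C=1/4$ remains. These are the tops of Kovalevskaya and of Goryachev–Chaplygin. This proves (a).

### 4.4 Non-symmetric bodies

Let $J=\operatorname{diag}(j_1,j_2,j_3)$ with $j_1<j_2<j_3$, and let $L\ne0$. A scaling turns the level $h$ into the level $j_2/2$ of the system with $L$ replaced by $gL$, where $g=j_2/(2h)$ is small.

For $g=0$ there are two hyperbolic periodic orbits $P_\pm$, on which $M=\pm e_2$. Let $a\perp e_2$ be a unit vector with $\langle a,Ja\rangle=j_2$. Put $b=a\times e_2$ and $\nu=\langle b,Ja\rangle\ne0$. Then
$$M=\frac{a}{\cosh\nu t}-e_2\tanh\nu t,\qquad N=b\cos\psi+(M\times b)\sin\psi,\qquad \psi=\psi_0-j_2t,$$
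is a cylinder of heteroclinic orbits. There are two pairs $\pm a$, with opposite signs of $\nu$. One pair leads from $P_+$ to $P_-$, and the other leads back.

The unperturbed integral $\frac12\langle M,(J-j_2)M\rangle$ vanishes on $P_\pm$ together with its differential. Its Melnikov function is
$$\nu\int_{-\infty}^{\infty}\frac{\langle L,M\rangle\sin\psi}{\cosh\nu t}\,dt
=\frac{\pi j_2\langle L,a\rangle\sin\psi_0}{\nu\sinh(\pi j_2/2|\nu|)}+\frac{\pi j_2L_2\cos\psi_0}{|\nu|\cosh(\pi j_2/2\nu)} .$$
This function has simple zeros unless $L=\pm b$. If the exception occurs for neither pair, then for small $g$ there is a transversal heteroclinic cycle, and hence a horseshoe.

Suppose that $L=\pm b$ for one pair, say the one leading from $P_-$ to $P_+$. This is the case of Hess. For every $g$ the torus $\langle M,L\rangle=0$ is invariant, and for small $g$ it consists of $P_\pm$ and two unsplit connections.

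Take a vector $a$ of the other pair. On the annular section $M_2=0$ near $M=a$, the traces $C^u$ of $W^u(P_+)$ and $C^s$ of $W^s(P_-)$ cross transversally. Choose coordinates $(\psi,\xi)$ on the annulus with $C^u=\{\xi=0\}$. Near a crossing choose coordinates $(\xi,\eta)$ with $C^s=\{\eta=0\}$.

An orbit starting with $|\xi|\le r$ and a small $\eta>0$ passes near $P_-$ and follows the torus to $P_+$. The sign of $\langle M,L\rangle$ is preserved, so the orbit returns to the section near $C^u$. Let $\Phi$ be this return map. As $\eta\to0$, we have $\xi\circ\Phi\to0$ uniformly. The lifted angle $\tilde\psi\circ\Phi$ tends uniformly to $-\infty$, since $N$ keeps turning about $M$ while the return time grows without bound.

Choose a small $\eta_1$, then a large integer $k$, and then a small $\eta_0>0$. For every periodic sequence $k_j\in\{k,k+1\}$, the Poincaré–Miranda theorem solves
$$\xi(\Phi z_j)=\xi(z_{j+1}),\qquad \tilde\psi(\Phi z_j)=\psi(z_{j+1})-2\pi k_j$$
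with all $z_j$ in the rectangle $|\xi|\le r$, $\eta_0\le\eta\le\eta_1$. As in Section 2.2, the entropy is positive. This proves (b), and Theorem 2. ∎

## 5. Proof of Theorem 3

By Theorem 2, only the Goryachev–Chaplygin top remains. Let $A=B=1$, $C=1/4$ and $L=(1,0,0)$. The function $F=M_3(M_1^2+M_2^2)-M_1N_3$ satisfies
$$\dot F=-\chi M_2 . \tag{15}$$
We show that a separatrix in $\mathcal M_0$ splits for small $\chi\ne0$.

We use a complex form of Chaplygin's separation of variables. For $z_1,z_2\in\mathbb C$ put $r_j=|z_j|^2$ and $R=r_1+r_2$. The formulae
$$M_1+iM_2=iz_1z_2,\quad M_3=\frac{r_1-r_2}2,\quad N_1+iN_2=\frac{z_1^2+z_2^2}{R},\quad N_3=\frac{2\operatorname{Im}(\bar z_1z_2)}{R}$$
define a double covering of $\mathcal M_0\cap\{M\ne0\}$, which identifies $(z_1,z_2)$ with $-(z_1,z_2)$. Fix $h=1+\frac32c^2$ with a small $c>0$, and let
$$Q(z)=\tfrac12|z|^6-\tfrac32c^2|z|^2-2(\operatorname{Im}z)^2 .$$
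Substitution gives $R(H-h)=Q(z_1)+Q(z_2)$. On the level $h$ we have $F=Q(z_1)$. With $dt=R\,d\tau$, equations (1) become
$$z_1'=-iQ_{\bar z}(z_1),\qquad z_2'=iQ_{\bar z}(z_2).$$

The points $\pm\sqrt c$ are non-degenerate saddles of $Q$, with value $-c^3$. Let $\zeta_1(\tau)$ be the solution of the first equation which joins them in the region $|z|^2>c$, $\operatorname{Im}z>0$, with $\zeta_1(0)\in i\mathbb R_+$.

The level $Q=c^3$ is a closed curve symmetric in both axes. Let $\zeta_2(\tau)$ be the solution of the second equation on this curve with $\zeta_2(0)\in-i\mathbb R_+$. Its period is $2T$, and $\zeta_2(\tau+T)=-\zeta_2(\tau)$.

The orbits $(\zeta_1(\tau),\zeta_2(\tau+\theta))$ fill a cylinder in $\mathcal E_{0,h}$, homoclinic to the hyperbolic periodic orbit $z_1=\pm\sqrt c$. On a section of this cylinder, $(\theta,F)$ are coordinates.

For small $\chi$ the periodic orbit persists in $\mathcal E_{\chi,h}$, and $\oint M_2\,dt=0$ on it by (15). Its unstable and stable manifolds trace analytic graphs $F=F^u(\theta)$ and $F=F^s(\theta)$. Integrate (15) along the asymptotic orbits, up to their returns to one fixed section of the periodic orbit. The values of $F$ at the two ends have the same limit, and the integrals of $M_2$ converge uniformly in $\chi$. Hence
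$$F^u-F^s=-\chi D(\theta)+o(\chi),$$
where
$$D(\theta)=\lim_{n\to\infty}\int_{-(n+1/2)T}^{(n+1/2)T}G\big(\zeta_1(\tau),\zeta_2(\tau+\theta)\big)\,d\tau,\qquad G=(r_1+r_2)\operatorname{Re}(z_1z_2).$$
Clearly $D(T)=-D(0)$. We show that $D(0)>0$ for small $c$.

Along our two solutions,
$$4(\operatorname{Im}\zeta_1)^2=(r_1-c)^2(r_1+2c),\qquad 4(\operatorname{Im}\zeta_2)^2=(r_2+c)^2(r_2-2c),$$
and $|r_j'|=4|\operatorname{Re}\zeta_j\operatorname{Im}\zeta_j|$. Each excursion into $r_j\ge1$ takes a bounded time. Where $r_j\le1$ we have
$$|r_1'|\asymp r_1(r_1-c),\qquad |r_2'|\asymp r_2^{3/2}(r_2-2c)^{1/2}.$$
Integration gives, with constants independent of $c$,
$$T\asymp\frac1c,\qquad r_1-c\le\frac{Ke^{-c|\tau|/K}}{1+|\tau|},\qquad 2c\le r_2\le\frac K{1+|\tau|}, \tag{16}$$
the last bound for $|\tau|\le T/2$.

Let $D_n$ be the contribution of the interval $|\tau-nT|\le T/2$ to $D(0)$. For $n=0$, (16) gives $G=O((1+|\tau|)^{-2})$. At $c=0$ we have $\zeta_2=\bar\zeta_1$. By dominated convergence,
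$$\lim_{c\to0}D_0=2\int_{-\infty}^\infty r_1^2\big|_{c=0}\,d\tau>0.$$

Now let $n\ne0$. If we replace $\zeta_1$ by its limit $\pm\sqrt c$, the integral vanishes, because $\operatorname{Re}\zeta_2$ is odd and $r_2$ is even about $nT$. By (16), this replacement changes $\zeta_1$ by $O(\sqrt c\,e^{-|n|/K'})$, with $K'$ independent of $c$. The derivative of $G$ in $z_1$ is $O(r_2^{3/2})$ there, and its integral over the interval is bounded. Hence
$$\sum_{n\ne0}|D_n|=O(\sqrt c),$$
and $D(0)>0$ for small $c$.

Fix such a $c$. For all small $\chi\neq0$ the analytic function $F^u-F^s$ changes sign. So the stable and unstable manifolds of a hyperbolic periodic orbit cross topologically. By the theorem of Burns and Weiss [5], such a crossing implies positive topological entropy. Thus $\mathcal E_{\chi,h}$ is chaotic. ∎

## 6. Remarks and Comments

The solutions $\zeta_\pm$ of Section 2.1 are the eigenvectors of the monodromy $t\mapsto t+2\pi i$ at $+\infty$. The solution decaying at $-\infty$ is an eigenvector of the monodromy at that end. Hence $\rho\ne0$ implies that these two matrices do not commute. This is the kind of obstruction used in [22, 14], and Theorem 5 turns it into real dynamics. For a saddle-centre such a link was found by Morales-Ruiz and Peris [15] and by Yagasaki [20]. For a real saddle, the transversal loops $\sigma_\pm$ alone produce no chaos in their neighbourhood [1, 2]. This is why the global Lemma 3 is needed.

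The two exceptional ratios have a simple meaning in equation (13). At Kovalevskaya's value $C=1/2$ its potential is reflectionless. At the Goryachev–Chaplygin value $C=1/4$ its ground state decays at exactly the normal exponent.

The ratios of the principal moments are restricted by (2) only in Lemma 1. So Theorems 2 and 3 hold for all positive $A,B,C$, except possibly for the non-physical symmetric bodies with $C>2A$. We do not claim that every manifold $\mathcal M_\chi$ contains a chaotic level, nor that the chaotic motions have positive measure.

## 7. Appendix

For real $a,b$ and $\kappa>0$, consider
$$\ddot f=\Big(\kappa^2+\frac{a+b\sinh t}{\cosh^2t}\Big)f,\qquad \Delta^2:=\tfrac14-a-ib. \tag{17}$$
This is the Schrödinger equation with the hyperbolic Scarf potential, whose scattering data are known [9]. We derive the one relation that we need. If $2\kappa\notin\mathbb Z$, let $f_\pm\sim e^{\pm\kappa t}$ be the Frobenius solutions at $+\infty$, and $g_\pm\sim e^{\pm\kappa t}$ those at $-\infty$.

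**Lemma 5.** *Let $2\kappa\notin\mathbb Z$. Then $g_+=\alpha f_++\beta f_-$ and $f_-=\alpha g_-+\beta'g_+$, with real coefficients, and*
$$\beta+\beta'=-\frac{2\operatorname{Re}\cos\pi\Delta}{\sin\pi\kappa}.$$

*Proof.* The pairs $f_\pm$ and $g_\pm$ have the same Wronskian. So the coefficient $\alpha$ is the same in both relations, and the coefficient of $f_+$ in $g_-$ is $-\beta'$.

Equation (17) is invariant under $t\mapsto i\pi-t$. Let $\mathcal Q$ send a solution $f(t)$ to $f(i\pi-t)$, continued along a half-turn which passes to the right of $i\pi/2$. The exponents at $i\pi/2$ are $\frac12\pm\Delta$. Hence
$$\operatorname{tr}\mathcal Q=e^{i\pi(1/2+\Delta)}+e^{i\pi(1/2-\Delta)}=2i\cos\pi\Delta.$$
The Frobenius series of $f_\pm$ converge for $\operatorname{Re}t>0$, and they give $\mathcal Qf_\pm=e^{\pm i\pi\kappa}g_\mp$. Therefore
$$\operatorname{tr}\mathcal Q=\beta e^{-i\pi\kappa}-\beta'e^{i\pi\kappa}.$$
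It remains to compare imaginary parts. ∎

**Lemma 6.** *Let $b=0$ and $a=-\ell(\ell+1)$ with $\ell>0$.*

1. *A non-zero solution decaying at both ends exists if and only if $\ell-\kappa$ is a non-negative integer.*
2. *If $2\kappa\notin\mathbb Z$, then $\beta=\beta'=\sin\pi\ell/\sin\pi\kappa$.*
3. *If $\kappa>\ell$, the solution with $f\sim e^{\kappa t}$ at $-\infty$ has $\dot f(0)>0$.*

*Proof.* The first statement is the classical Pöschl–Teller spectrum [12, §23]. The second follows from Lemma 5, since the equation is even and $\Delta=\ell+\frac12$.

For the third, note that $f_0=\cosh^{-\ell}t$ solves (17) with $\kappa$ replaced by $\ell$. The function $W=\dot ff_0-f\dot f_0$ vanishes at $-\infty$, and $\dot W=(\kappa^2-\ell^2)ff_0$. So $W>0$ and $f/f_0$ increases as long as $f>0$, and hence for all $t$. Finally, $\dot f(0)=W(0)>0$. ∎
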